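\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\HH}{H}
\newcommand\Torelli{\mathcal{I}}
\newcommand\Z{\mathbb{Z}}

\title{Generating the Torelli group by pushing handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Putman's theorem that for $g \geq 3$ the Torelli group $\Torelli_g$ is
generated by cubically many elements, each supported in genus $3$.  The proof does not assume
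Johnson's finite generation theorem, even for $g=3$.  It produces exactly $\binom{2g+1}{3}$
generators, which is the least possible number.
\end{abstract}

\section{Introduction}

Write $\Sigma_{g,n}$ for the compact connected oriented surface of genus $g$ with $n$ boundary
circles and $\Mod_{g,n}$ for its mapping class group, dropping $n$ when it is $0$.  When
$n \leq 1$, the mapping classes that act trivially on $\HH_1(\Sigma_{g,n};\Z)$ form the
\emph{Torelli group} $\Torelli_{g,n}$.  Throughout the paper, $g \geq 3$.

\paragraph{Earlier generating sets.}
By a long calculation, Johnson \cite{JohnsonFinite} found finite generating sets for $\Torelli_g$
and $\Torelli_{g,1}$.  Their size is exponential in $g$.  He also showed \cite{JohnsonAbel} that
the abelianizations of these groups need $\binom{2g+1}{3}$ and $\binom{2g+1}{3}+2g+1$ generators,
respectively, and he conjectured that cubically many generators suffice for the groups themselves.
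Putman \cite{PutmanSmall} proved the conjecture, with the bounds $57\binom{g}{3}$ and
$57\binom{g}{3}+2g+1$.  Church and Putman \cite{ChurchPutman} refined his result to get
$42\binom{g}{3}$ for both groups, and Stylianakis \cite{Stylianakis} recently obtained a cubic
bound for surfaces with two boundary components.

\paragraph{Main theorem.}
We reprove Putman's theorem in the following sharp form.

\begin{maintheorem}
\label{theorem:count}
For $g \geq 3$, the group $\Torelli_g$ is generated by $\binom{2g+1}{3}$ elements, and
$\Torelli_{g,1}$ is generated by $\binom{2g+1}{3}+2g+1$ elements.
\end{maintheorem}

\noindent
This implies the bounds of Putman and of Church--Putman, because
\[
35\binom{g}{3} - \binom{2g+1}{3} = \frac{g(g-3)(9g-8)}{2} \geq 0 .
\]

Our generators lie in the same subsurfaces as Putman's.  Divide a sphere into two polar discs
$D_+$ and $D_-$ and a ring of $g$ rectangles, and take a connected sum with a torus inside each
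rectangle.  The result is $\Sigma_g$, and the rectangles have become one-holed tori
$R_1,\ldots,R_g$, indexed modulo $g$.  The \emph{top} and \emph{bottom} of $R_i$ lie on $D_+$ and
$D_-$, and its \emph{right side} is the \emph{left side} of $R_{i+1}$.  Set
\[
R_{ijk} = D_+ \cup D_- \cup R_i \cup R_j \cup R_k \qquad (1 \leq i<j<k \leq g).
\]

\begin{maintheorem}
\label{theorem:main}
For $g \geq 3$, the group $\Torelli_g$ is generated by $\binom{2g+1}{3}$ elements, each of which
is supported on one of the subsurfaces $R_{ijk}$.
\end{maintheorem}

\noindent
This contains \cite[Theorem B]{PutmanSmall}, which had been conjectured by Brendle and Farb.  It
also implies Theorem \ref{theorem:count}.  Indeed, let $U\Sigma_g$ be the unit tangent bundle.
Capping off the boundary does not change $\HH_1$, so the Birman exact sequence
\cite[\S 4.2.5]{Primer} restricts to
\[
1 \longrightarrow \pi_1(U\Sigma_g) \longrightarrow \Torelli_{g,1} \longrightarrow \Torelli_g
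\longrightarrow 1,
\]
and $\pi_1(U\Sigma_g)$ has $2g+1$ generators.

\begin{remark}
Johnson asked whether $\binom{2g+1}{3}$ generators suffice, and he showed that they do when $g=3$;
see \cite[Question 5.2]{Margalit}.  As far as we know, the question was open for $g \geq 4$.
\end{remark}

\paragraph{What the proof uses.}
Putman's argument is an induction on $g$.  The inductive step needs the connectivity of the
complex of homologous curves, the theory of Torelli groups of subsurfaces, and Tomaszewski's basis
for the commutator subgroup of a free group.  The count then rests on Johnson's calculation in
genus $3$.  We need none of these.  In particular we get a geometric proof that $\Torelli_3$ is
finitely generated, as requested in \cite[Problem 5.3]{Margalit}.  (A different proof in genus
$3$, using moduli spaces, was announced by Hain; see \cite{PutmanSmall}.)

Apart from basic facts about push maps and Lickorish's generators for $\Mod_g$, our only input is
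the classical \emph{infinite} generating set for $\Torelli_g$.  Let $T_y$ denote the Dehn twist
about a curve $y$.

\begin{theorem}[Johnson \cite{JohnsonFirst}, after Birman \cite{Birman} and Powell \cite{Powell}]
\label{theorem:bp}
For $g \geq 3$, the group $\Torelli_g$ is generated by the elements $T_yT_{y'}^{-1}$, where $y$
and $y'$ are disjoint nonseparating curves that together bound a two-holed torus.
\end{theorem}

\noindent
Hatcher and Margalit \cite{HatcherMargalit} give a self-contained proof of this.

\paragraph{Good handles.}
Fix a subgroup $\Gamma$ of $\Torelli_g$, and call a one-holed torus in $\Sigma_g$ good if $\Gamma$
contains all the mapping classes that push it around the surface.  Goodness spreads by two rules.
First, if $g-1$ out of $g$ disjoint one-holed tori are good, then so is the last
(\S\ref{section:push}).  Second, the one-holed tori containing a fixed curve correspond to the
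arcs joining two points on a surface of genus $g-1$, and if all but one of the arcs in a
quadrangulation of that surface are good, then so is the last (\S\ref{section:arcs}).  In
\S\ref{section:ring} we use the two rules to show that a certain subgroup is normal in $\Mod_g$,
and in \S\ref{section:main} we list the generators.

\paragraph{Sources of the ideas.}
The plan of proving that a candidate subgroup is normal is Johnson's \cite{JohnsonFinite}, and so
are the description of pushes in \S\ref{section:push} and the telescoping product in Lemma
\ref{lemma:disjoint}(a) \cite{JohnsonFinite,JohnsonFirst}.  Relations in $\Torelli_g$ that come
from push subgroups appear in Putman's presentation \cite{PutmanInfinite}, and Margalit
\cite{Margalit} suggested that such relations might explain Johnson's calculation.  The ring of
subsurfaces, and the idea of first working in the stabilizer of a curve, come from
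\cite{PutmanSmall}.  In \S\ref{section:arcs} we use the index of a cusped disc from the theory of
train tracks \cite{PennerHarer}, Tutte's correspondence between maps and quadrangulations
\cite{Tutte}, and chord slides (see \cite{Bene}).  We prove what we need about these three.

\section{Pushing handles}
\label{section:push}

Curves are simple and closed, and curves and subsurfaces are taken up to isotopy.  Thus we may
shrink the $R_i$ slightly and regard them as disjoint.  A \emph{handle} is a subsurface
$h \cong \Sigma_{1,1}$ of $\Sigma_g$, and $T_h$ is the twist about its boundary.  If $Y$ is a
connected subsurface with two boundary components $y$ and $y'$, set
$t_Y = T_yT_{y'}^{-1} \in \Torelli_g$.  This is defined only up to inversion, which will never
matter.

Let $h$ be a handle.  Replace it by a disc to get a closed surface $\widehat\Sigma$ of genus
$g-1$, and fix a unit tangent vector $\xi$ at the center of the disc.  Dragging the disc, and $h$
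with it, along loops in the unit tangent bundle defines a homomorphism
\[
\Push \colon \pi_1(U\widehat\Sigma,\xi) \longrightarrow \Mod_g ;
\]
see \cite[\S 4.2.5]{Primer} and \cite{JohnsonFinite}.  Call its image $P(h)$.  We have
$fP(h)f^{-1} = P(f(h))$ for $f \in \Mod_g$.  The homomorphism has two standard properties.
\begin{itemize}
\item The class of the circle fiber maps to $T_h^{\pm 1}$.
\item Let $\ell$ be a smooth simple loop in $\widehat\Sigma$ that starts and ends with velocity
$\xi$, and let $\vec\ell$ be its loop of unit tangent vectors.  Putting $h$ back into an annular
neighborhood of $\ell$ gives a two-holed torus $Y(\ell)$, and $\vec\ell$ maps to
$t_{Y(\ell)}^{\pm 1}$.  (To see this, rotate the middle of the annulus through one full turn.)
\end{itemize}
Every two-holed torus containing $h$ has the form $Y(\ell)$, and the fiber generates the kernel of
$\pi_1(U\widehat\Sigma) \to \pi_1(\widehat\Sigma)$.  This gives the following.

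\begin{lemma}
\label{lemma:push}
Let $h$ be a handle.
\begin{enumerate}
\item[(a)] If $Y$ is a two-holed torus containing $h$, then $t_Y \in P(h)$.
\item[(b)] If the simple loops $\ell_1,\ldots,\ell_n$ generate $\pi_1(\widehat\Sigma)$, then $T_h$
and the $t_{Y(\ell_i)}$ generate $P(h)$.  In particular, $P(h) \subset \Torelli_g$.
\end{enumerate}
\end{lemma}

From now on, $\Gamma$ is a subgroup of $\Torelli_g$.

\begin{definition}
A handle $h$ is \emph{good} (for $\Gamma$) if $P(h) \subset \Gamma$.  A nonseparating curve is
\emph{good} if every handle containing it is good.
\end{definition}

\begin{lemma}
\label{lemma:disjoint}
The following hold.
\begin{enumerate}
\item[(a)] Let $Z \subset \Sigma_g$ be a connected subsurface of genus $k \geq 1$ with two boundary
components.  If $Z$ contains $k$ disjoint good handles, then $t_Z \in \Gamma$.  In particular,
$t_Y \in \Gamma$ for every two-holed torus $Y$ whose complement is connected and contains $g-2$
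disjoint good handles.
\item[(b)] A handle $h$ is good if its complement contains $g-1$ disjoint good handles.
\item[(c)] A handle $h$ is good if its complement contains $g-2$ good handles and a good curve
$z$, all disjoint from each other.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Removing the $k$ handles from $Z$ leaves a planar surface.  So there are disjoint curves
$y_0,\ldots,y_k$ with $\partial Z = y_0 \cup y_k$ such that $y_{i-1} \cup y_i$ bounds a two-holed
torus containing the $i$th handle.  Each $T_{y_{i-1}}T_{y_i}^{-1}$ lies in $\Gamma$ by Lemma
\ref{lemma:push}(a), and their product is $t_Z$.  For the second statement, take $Z$ to be the
complement of $Y$.

(b) Let $Z$ be the complement of $h$ with a small disc removed.  Then $t_Z = T_h^{\pm 1}$, so
$T_h \in \Gamma$ by (a).  The standard generators of $\pi_1(\widehat\Sigma)$ are nonseparating
simple loops $\ell$, each of which misses all but one of the $g-1$ good handles.  By (a), each
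$t_{Y(\ell)}$ lies in $\Gamma$.  Now apply Lemma \ref{lemma:push}(b).

(c) Removing $h$ and the $g-2$ good handles leaves a surface in which $z$ is still nonseparating.
So this surface contains a handle containing $z$.  That handle is good, and (b) applies.
\end{proof}

\section{The handles that contain a curve}
\label{section:arcs}

Fix a nonseparating curve $c$.  Cut $\Sigma_g$ along $c$ and collapse the two new boundary circles
to points $p$ and $q$.  This gives a closed surface $S_c$ of genus $g-1$.  An \emph{arc} is a
simple arc in $S_c$ from $p$ to $q$, up to isotopy fixing $p$ and $q$.  A \emph{system} is a finite
set of arcs with disjoint interiors.

A disc neighborhood of an arc $\delta$ corresponds to a handle $h(\delta) \supset c$ in $\Sigma_g$.
Every handle containing $c$ arises in this way, since cutting it along $c$ gives a pair of pants.
Write $T_\delta = T_{h(\delta)}$, and call $\delta$ \emph{good} if $h(\delta)$ is.  Thus $c$ is
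good if and only if all arcs are good.

If $\delta$ and $\delta'$ are two arcs of a system, then an annular neighborhood of the circle
$\delta \cup \delta'$ corresponds to a two-holed torus $Y(\delta,\delta')$ that contains both
$h(\delta)$ and $h(\delta')$.  Write $t(\delta,\delta') = t_{Y(\delta,\delta')}$.  Replacing
$h(\delta)$ by a disc gives back $S_c$, and collapsing $\delta$ turns the other arcs of the system
into simple loops.  These loops generate the fundamental group if the system cuts $S_c$ into
discs.  So Lemma \ref{lemma:push} says the following.
\begin{enumerate}
\item[(A1)] If $\delta$ or $\delta'$ is good, then $t(\delta,\delta') \in \Gamma$.
\item[(A2)] Suppose that the system $\{\delta,\delta_1,\ldots,\delta_n\}$ cuts $S_c$ into discs.
If $\Gamma$ contains $T_\delta$ and all the $t(\delta,\delta_i)$, then $\delta$ is good.
\end{enumerate}

A \emph{frame} is a system of $2g$ arcs that cuts $S_c$ into a quadrilateral and a $(4g-4)$-gon.
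This section shows that one frame is enough to test whether $c$ is good.

\begin{lemma}
\label{lemma:frame}
If all the arcs of some frame are good, then $c$ is good.
\end{lemma}

\noindent
The proof rests on the next lemma, which obtains $T_\delta$ from four other pushes.

\begin{lemma}
\label{lemma:quad}
Let $\delta$ belong to a system that cuts $S_c$ into discs.  Suppose that the other arcs of the
system are good, and that one of the discs is a quadrilateral $Q$ that does not have $\delta$ as a
side.  Then $\delta$ is good.
\end{lemma}

\begin{proof}
By (A1) and (A2), we only need $T_\delta \in \Gamma$.  Collapse $\delta$ to a point.  The other
arcs become loops at this point.  In the cyclic order around it, their outgoing ends, which came
from $p$, are consecutive, and so are their incoming ends, which came from $q$.  We can therefore
smooth the loops so that they stay disjoint away from the point and all pass through it with the
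same velocity $\xi$.  Since $\delta$ is not a side of $Q$, each corner of $Q$ lies between two
outgoing ends or between two incoming ends.  So all four corners become cusps.

The boundary of $Q$ reads $\delta_1\delta_2^{-1}\delta_3\delta_4^{-1}$ for some good arcs
$\delta_i$.  Consider the loop
\[
w = \vec\delta_1 \cdot (\vec\delta_2)^{-1} \cdot \vec\delta_3 \cdot (\vec\delta_4)^{-1}
\]
in the unit tangent bundle, and trivialize this bundle over the disc $Q$.  As we go around
$\partial Q$, the direction of travel makes one full turn.  Each cusp accounts for half a turn, so
the four sides account for $1 - 4 \cdot \frac12 = -1$ turns.  Along each side the vector $w$ is
plus or minus the direction of travel, and it does not jump at the cusps.  Hence $w$ makes $-1$
turns, so it is homotopic to the fiber or its inverse.  Applying $\Push$ gives
\[
T_\delta^{\pm 1} = t(\delta,\delta_1)^{\pm 1}\, t(\delta,\delta_2)^{\pm 1}\,
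t(\delta,\delta_3)^{\pm 1}\, t(\delta,\delta_4)^{\pm 1},
\]
and the right side lies in $\Gamma$ by (A1).
\end{proof}

A \emph{quadrangulation} is a system that cuts $S_c$ into quadrilaterals.  By Euler characteristic
there are $2g-2 \geq 4$ quadrilaterals, and a given arc is a side of at most two.  So Lemma
\ref{lemma:quad} has the following consequence.
\begin{enumerate}
\item[(A3)] If all but one of the arcs of a quadrangulation are good, then so is the last.
\end{enumerate}
Notice that this count fails for $g=2$.

\begin{proof}[Proof of Lemma \ref{lemma:frame}]
Add diagonals to the $(4g-4)$-gon, one at a time, until the frame becomes a quadrangulation.  The
original quadrilateral is never touched, so each new arc is good by Lemma \ref{lemma:quad}.

A \emph{rose} is a set of $2g-2$ simple loops at $p$, disjoint elsewhere, that cuts $S_c$ into a
single polygon with $q$ in its interior.  Its \emph{spokes} are the arcs joining the corners of
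this polygon to $q$.  They form a quadrangulation, with one quadrilateral around each loop.
Conversely, the $p$-to-$p$ diagonals of a quadrangulation form a rose whose spokes are the given
arcs.  We thus have a rose $X$ whose spokes are all good.

Let $x$ and $y$ be loops of a rose that give consecutive sides of its polygon.  Cut off their
common corner by a diagonal $x'$, so that $x$, $y$ and $x'$ bound a triangle not containing $q$.
Replacing $x$ by $x'$ gives a new rose, obtained by \emph{sliding} an end of $x$ along $y$.  The
only spoke that crosses $x'$ is the one at the corner we cut off, so a slide changes just one
spoke.  Write $X' \sim X$ if $X'$ is isotopic to a rose obtained from $X$ by a sequence of slides.
By (A3), all the spokes of such an $X'$ are good.

Let $\Pi \cong \pi_1(S_c \setminus \{p\},q)$ be the group of mapping classes of $(S_c,p,q)$
obtained by pushing $q$ around loops.  We claim that $f(X) \sim X$ for all $f \in \Pi$.  Slides are
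reversible, and homeomorphisms take slides to slides, so it is enough to check generators.  For
$x \in X$, the other loops of $X$ cut $S_c$ into an annulus that contains $q$, and $x$ runs across
this annulus.  Let $z_1$ and $z_2$ be curves parallel to its two boundary circles, with $q$ between
them.  Sliding an end of $x$ once around the $i$th boundary circle, one side at a time, has the
effect of $T_{z_i}$ or $T_{z_i}^{-1}$, according to the direction we choose.  Doing this at both
ends shows that $T_{z_1}T_{z_2}^{-1}(X) \sim X$.  But $T_{z_1}T_{z_2}^{-1}$ is the push of $q$
around the core of the annulus \cite[Fact 4.7]{Primer}.  As $x$ varies, these cores are the loops
dual to $X$, so they generate $\pi_1(S_c \setminus \{p\},q)$.  This proves the claim.

Finally, $\Pi$ acts transitively on arcs: to take one arc to another, push $q$ back along the
first until it is close to $p$, and then out along the second.  So every arc is a spoke of $f(X)$
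for some $f \in \Pi$, and is therefore good.
\end{proof}

\section{Curves in the subsurfaces $R_i$}
\label{section:ring}

Here we reduce the generation of $\Torelli_g$ to a statement about the ring $R_1,\ldots,R_g$.

\begin{lemma}
\label{lemma:generate}
If every nonseparating curve in every $R_i$ is good, then $\Gamma = \Torelli_g$.
\end{lemma}

We begin by choosing frames.  In each $R_j$, take disjoint arcs $\alpha_j$ and $\beta_j$ from the
top to the bottom that cut $R_j$ into a disc.  Go around this disc in a suitable direction,
ignoring the pieces of the top and bottom.  One meets
\[
\text{the left side},\quad \alpha_j,\quad \beta_j,\quad \text{the right side},\quad
\alpha_j,\quad \beta_j .
\]
Let $\gamma_j$ be the arc across the disc that separates the first three of these from the last
three.  It also runs from the top to the bottom.  None of $\alpha_j$, $\beta_j$, $\gamma_j$
separates $R_j$.  Let $a_j$, $b_j$, $e_j$ be the nonseparating curves in $R_j$ that are disjoint
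from $\alpha_j$, $\beta_j$, $\gamma_j$, respectively.

Now let $c$ be a nonseparating curve in $R_i$.  In $S_c$, the subsurface $D_+ \cup R_i \cup D_-$
becomes a disc containing $p$ and $q$.  After an isotopy inside this disc, which we choose once for
each $c$, we may place $p$ and $q$ at the centers of $D_+$ and $D_-$.  For $j \neq i$, extend
$\alpha_j$, $\beta_j$, $\gamma_j$ radially to $p$ and $q$, keeping their names.  Let $m$ be the arc
from $p$ to $q$ inside the disc, so that $h(m) = R_i$.  The arcs
\begin{equation}
\label{eqn:basic}
m \quad \text{and} \quad \alpha_j,\ \beta_j \quad (j \neq i)
\end{equation}
cut $S_c$ into a single disc, made of the cut-open $R_j$ glued in a row.  The arc $\gamma_{i+1}$
cuts off from it a quadrilateral with sides $m$, $\alpha_{i+1}$, $\beta_{i+1}$, $\gamma_{i+1}$.  So
\eqref{eqn:basic} and $\gamma_{i+1}$ form a frame, the \emph{standard frame} of $c$.

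The handle $h(\alpha_j)$ is disjoint from $a_j$ and from the $g-2$ handles $R_k$ with
$k \neq i,j$, and similarly for $\beta_j$ and $\gamma_j$.  Lemma \ref{lemma:disjoint}(c) therefore
gives the following.
\begin{enumerate}
\item[(A4)] Suppose that all the $R_k$ are good handles, and let $j \neq i$.  If $a_j$, $b_j$ or
$e_j$ is good, then so is the arc $\alpha_j$, $\beta_j$ or $\gamma_j$ in $S_c$, respectively.
\end{enumerate}

\begin{lemma}
\label{lemma:spread}
Fix $i$.  Suppose that $e_{i+1}$ is good, and that $a_j$ and $b_j$ are good for all $j \neq i$,
with the possible exception of $b_{i-1}$.  Then every nonseparating curve $c$ in $R_i$ is good.
\end{lemma}

\begin{proof}
For $j \neq i$, the handle $R_j$ is good because it contains $a_j$.  Hence $R_i = h(m)$ is good by
Lemma \ref{lemma:disjoint}(b).  Together with (A4), this shows that every arc of the standard frame
of $c$ is good, except possibly $\beta_{i-1}$.  Since $g \geq 3$, that arc is not a side of the
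quadrilateral, so it is good by Lemma \ref{lemma:quad}.  Now apply Lemma \ref{lemma:frame}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:generate}]
Let $\Delta$ be the smallest subgroup of $\Torelli_g$ for which all nonseparating curves in all the
$R_i$ are good.  It is generated by the $P(h)$, where $h$ contains such a curve, and it lies in
$\Gamma$.  We will show that $\Delta$ is normal in $\Mod_g$.

Lickorish's theorem \cite[Theorem 4.13]{Primer} says that $\Mod_g$ is generated by the twists about
$3g-1$ curves.  These can be placed as follows.  Each $R_j$ contains two of them, one of which is
$a_j$.  The others are $d_1,\ldots,d_{g-1}$, where $d_k \subset R_k \cup R_{k+1}$ is a band sum of
$a_k$ and $a_{k+1}$, and in particular is disjoint from $a_k$.

A twist about a curve in $R_j$ permutes the curves in each $R_i$, so it normalizes $\Delta$.  Let
$f = T_{d_k}^{\pm 1}$.  A curve $z$ is good for $f^{-1}\Delta f$ exactly when $f(z)$ is good for
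$\Delta$.  Since $f$ fixes $a_k$ and all curves in the $R_j$ with $j \neq k,k+1$, the nonseparating
curves among these are good for $f^{-1}\Delta f$.  Apply Lemma \ref{lemma:spread} to the group
$f^{-1}\Delta f$, first with $i=k+1$ and then with $i=k$.  We find that all nonseparating curves in
$R_{k+1}$ and $R_k$ are good for it as well.  Thus $\Delta \subset f^{-1}\Delta f$.  This holds for
both signs, so $T_{d_k}$ normalizes $\Delta$.

So $\Delta$ is normal.  As $\Mod_g$ acts transitively on handles, $\Delta$ contains $P(h)$ for
every handle $h$.  By Lemma \ref{lemma:push}(a) it contains $t_Y$ for every two-holed torus $Y$,
and Theorem \ref{theorem:bp} gives $\Delta = \Torelli_g$.
\end{proof}

\section{Proof of main theorem}
\label{section:main}

It remains to choose elements that make the standard frames good.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $\Gamma$ be generated by the following elements.  In each line, the arcs belong to the standard
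frame of the indicated curve $c$.
\begin{enumerate}
\item For $c = a_i$ with $1 \leq i < g$: the twist $T_m$, and the elements $t(m,\alpha_j)$ and
$t(m,\beta_j)$ for $j \neq i$, omitting the two with $(i,j) = (1,g)$.
\item For $c \in \{a_i,b_i\}$ and $i<j \leq g$: the twists $T_{\alpha_j}$ and $T_{\beta_j}$.
\item For $c \in \{a_i,b_i\}$ and $i<j<k \leq g$: the elements $t(\delta,\delta')$ with
$\delta \in \{\alpha_j,\beta_j\}$ and $\delta' \in \{\alpha_k,\beta_k\}$.
\item For $c \in \{a_i,b_i\}$ with $1 \leq i \leq g$, and also for $c = e_1$ with $i=1$: the twist
$T_{\gamma_{i+1}}$.
\end{enumerate}
Each of these is supported on the union of $D_+$, $D_-$ and at most three of the $R_j$.  Their
number is
\[
\bigl((g-1)(2g-1)-2\bigr) + 4\binom{g}{2} + 8\binom{g}{3} + (2g+1)
= \frac{4g^3-g}{3} = \binom{2g+1}{3}.
\]
We prove that $\Gamma = \Torelli_g$ in three steps.

\medskip\noindent
\emph{Step 1: the handles $R_i$ are good.}
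For $1<i<g$, this follows from (A2) and the generators of type 1.  For the two omitted elements,
the two-holed torus has a connected complement that contains $R_2,\ldots,R_{g-1}$.  So these
elements lie in $\Gamma$ by Lemma \ref{lemma:disjoint}(a), and $R_1$ is good too.  Then $R_g$ is
good by Lemma \ref{lemma:disjoint}(b).

\medskip\noindent
\emph{Step 2: the curves $a_1,b_1,\ldots,a_g,b_g,e_1$ are good.}
Let $c \subset R_i$ be one of them, and assume that those listed before it are good.  We check the
arcs of its standard frame.  The arc $m$ is good by Step 1.  If $a_j$ and $b_j$ are listed before
$c$, with $j \neq i$, then $\alpha_j$ and $\beta_j$ are good by (A4).

An arc of \eqref{eqn:basic} remains only when $c \in \{a_i,b_i\}$, and it is then some
$\delta \in \{\alpha_j,\beta_j\}$ with $j>i$.  The twist $T_\delta$ is a generator of type 2.  By
(A2), the arc $\delta$ is good provided that $t(\delta,\delta') \in \Gamma$ for every other arc
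$\delta'$ of \eqref{eqn:basic}.  There are three cases.
\begin{itemize}
\item If $\delta'=m$, or if $\delta' \in \{\alpha_k,\beta_k\}$ with $k<i$, then $\delta'$ is good
and (A1) applies.
\item If $\delta' \in \{\alpha_k,\beta_k\}$ with $k>i$ and $k \neq j$, then $t(\delta,\delta')$ is
a generator of type 3.
\item If $\{\delta,\delta'\} = \{\alpha_j,\beta_j\}$, then the complement of $Y(\delta,\delta')$ is
connected and contains the $R_k$ with $k \neq i,j$, so Lemma \ref{lemma:disjoint}(a) applies.
\end{itemize}
Thus all the arcs of \eqref{eqn:basic} are good.  Since $T_{\gamma_{i+1}}$ is a generator of type
4, the arc $\gamma_{i+1}$ is good by (A1) and (A2).  Lemma \ref{lemma:frame} now shows that $c$ is
good.

\medskip\noindent
\emph{Step 3: conclusion.}
By Step 2 and Lemma \ref{lemma:spread} with $i=g$, every nonseparating curve in $R_g$ is good.
This includes $e_g$, so the lemma applies with $i=g-1$, and so on down to $i=1$.  By Lemma
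\ref{lemma:generate}, we have $\Gamma = \Torelli_g$.
\end{proof}

\end{document}
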